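# A Kodaira-type classification in arbitrary codimension for holomorphic Lagrangian fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hwang and Oguiso extended Kodaira's list to the general singular fibers of a holomorphic Lagrangian fibration. We study fibers of arbitrary codimension. At every point of the base, either the local monodromy group contains a non-abelian free group, or the germ of the discriminant, labelled by Kodaira types, is a product of weighted homogeneous models. The models are hyperplane arrangements modulo Weyl groups, discriminants of crystallographic reflection groups, seven monomial series, and finitely many exceptional cones. Exceptional cones exist exactly in dimensions 2, 3 and 4, and there are fourteen in dimension 2.

Key words: holomorphic Lagrangian fibration, local monodromy, complex reflection group

MSC: 14D06, 14J42, 20F55, 32G20.

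## 1. Introduction

Let $(M,\omega)$ be a Kähler holomorphic symplectic manifold of dimension $2n$, compact or not, and let $f:M\to B$ be a proper Lagrangian fibration over a complex manifold. By [HO1], the critical values of $f$ form a hypersurface, and the fiber over a general point of it is swept out by curves from Kodaira's list or by their infinite analogues. We are interested in the remaining points.

**Question 1.1** *What replaces Kodaira's list at a point of arbitrary codimension?*

We first say what is to be classified. The *action variables* are the multivalued functions on $B$ obtained by integrating a primitive of $\omega$ over 1-cycles in the smooth fibers. Let $\Delta$ be the union of those components of the critical hypersurface whose monodromy is non-trivial. Around such a component, the monodromy is that of a Kodaira fiber plus the identity. Moreover, one action variable equals $t^\kappa$ for a local equation $t$ of the component (Proposition 2.3):

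| type | $I$ | $II$ | $III$ | $IV$ | $I_0^*$, $I^*$ | $IV^*$ | $III^*$ | $II^*$ |
|---|---|---|---|---|---|---|---|---|
| $\kappa$ | $1$ | $5/6$ | $3/4$ | $2/3$ | $1/2$ | $1/3$ | $1/4$ | $1/6$ |

Here $I$ and $I^*$ stand for $I_m$ and $I_m^*$ with $m>0$. These are types of monodromy, and multiple fibers are allowed. We call $\Delta$, with these labels, the *discriminant*.

For $b\in B$, let $\Gamma_b$ be the monodromy group of $f$ on the first homology of the fibers, over a small ball around $b$. We call $b$ *tame* if $\Gamma_b$ contains no non-abelian free group. By [Ti], this means that $\Gamma_b$ is virtually solvable. All normal crossing points of $\Delta$ are tame, and so are all points of an isotrivial fibration. An ordinary cusp in a versal family of Jacobians, where $\Gamma_b=SL_2(\mathbf Z)$, is not tame.

Our answer involves two kinds of models.

An *arrangement model* is given by a $\mathbf Q$-vector space $N_0$, a finite set of lines spanning it, and a finite reflection group $W\subset GL(N_0)$ permuting these lines. Its base is $(N_0\otimes\mathbf C)^*/W$. Each line defines a hyperplane of $(N_0\otimes \mathbf C)^*$. The image of this hyperplane has type $I^*$ if it is a mirror of $W$, and type $I$ otherwise. The other mirrors have type $I_0^*$.

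Call a finite complex reflection group $G\subset GL(A)$ *crystallographic* if $\operatorname{tr}g+\operatorname{tr}g^{-1}\in\mathbf Z$ for all $g\in G$. Let $\psi:C\to A/G$ be a finite map from a smooth space. We call $\psi$ *admissible* if it is unramified outside the image of the mirrors, and if

$$\kappa:=k/m\le 1$$

for every prime divisor of $C$ lying over a mirror. Here $k$ is the ramification index of $\psi$, and $m$ is the order of the pointwise stabilizer of the mirror. The divisors with $\kappa<1$ are labelled by the table, with $\kappa=1/2$ meaning $I_0^*$.

A *reflection cone* of rank $r$ is an admissible weighted homogeneous map $\psi:C=\mathbf C^r\to A/G$ such that $G$ is irreducible and crystallographic, and the normalization $\tilde C$ of $C\times_{A/G}A$ is irreducible. Weights are normalized so that linear forms on $A$ have weight 1.

**Theorem 1.2** *Let $b$ be a tame point. Then the germ $(B,b)$, with its discriminant, is isomorphic to the germ at the origin of a product*

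$$\mathbf C^d\times B_0\times C_1\times\cdots\times C_s .$$

*Here $\mathbf C^d$ has empty discriminant, $B_0$ is an arrangement model with group $W$, and the $C_i\to A_i/G_i$ are reflection cones. The linear coordinates of the models are action variables of $f$, up to additive constants. Moreover,*

$$\Gamma_b\cong\Gamma_0\times G_1\times\cdots\times G_s,$$

*where $\Gamma_0$ is an extension of $W$ by an abelian group generated by transvections.*

We use the notation of [ST] for reflection groups.

**Theorem 1.3** *Every reflection cone is one of the following.*

*(1) A quotient cone $C=A/G$.*

*(2) A monomial cone $C=\mathbf C^r_t/G(\ell,\ell,r)$, with action variables $t_1^\kappa,\dots,t_r^\kappa$, where*

$$(\kappa,\ell)=(\tfrac56,1),\ (\tfrac56,5),\ (\tfrac34,1),\ (\tfrac34,3),\ (\tfrac23,1),\ (\tfrac23,2),\ (\tfrac23,4).$$

*(3) One of finitely many exceptional cones. For these, $G$ is $G_4$, $G_5$, $G_8$, $G_{25}$, $G_{26}$ or $G_{32}$, and $1<\deg\psi\le|G|$.*

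*Exceptional cones of rank $r$ exist if and only if $r=2,3,4$. Those of rank 2 are the following fourteen.*

| no. | $G$ | weights of $u,v$ | discriminant |
|---|---|---|---|
| 1 | $G_4$ | $4/3,\ 2$ | $IV$: $v^2=u^3$ |
| 2 | $G_4$ | $2,\ 4$ | $IV$: $v=u^2$; $IV^*$: $v=0$ |
| 3 | $G_4$ | $2,\ 2$ | $IV$: $uv(u-v)=0$ |
| 4 | $G_5$ | $6/5,\ 12/5$ | $IV$: $v(v-u^2)=0$ |
| 5 | $G_5$ | $3,\ 3$ | $IV$: $uv(u^2-v^2)=0$ |
| 6 | $G_5$ | $6,\ 6$ | $IV$: $u=v$; $IV^*$: $uv=0$ |
| 7 | $G_5$ | $3,\ 6$ | $IV$: $u(v-u^2)=0$; $IV^*$: $v=0$ |
| 8 | $G_5$ | $2,\ 6$ | $IV$: $v=u^3$; $IV^*$: $v=0$ |
| 9 | $G_5$ | $2,\ 3$ | $IV$: $v(v^2-u^3)=0$ |
| 10 | $G_8$ | $8/7,\ 12/7$ | $III$: $v^2=u^3$ |
| 11 | $G_8$ | $2,\ 6$ | $III$: $v=u^3$; $III^*$: $v=0$ |
| 12 | $G_8$ | $2,\ 3$ | $III$: $v^2=u^3$; $I_0^*$: $v=0$ |
| 13 | $G_8$ | $3/2,\ 2$ | $III$: $v^3=u^4$ |
| 14 | $G_8$ | $2,\ 2$ | $III$: $v(u^3-v^3)=0$ |

In particular, for each $n$ there are only finitely many germs of discriminants with finite monodromy. For $n=1$, the models are the types in Kodaira's list.

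The proof of Theorem 1.2 also allows singular total spaces (see Section 2). In that setting no reflection cone can be omitted.

**Theorem 1.4** *Every reflection cone $C$ occurs for a projective fibration $X\to C$ with isotropic fibers, where $X$ is a symplectic variety of dimension $2\dim C$ with terminal singularities. Cone no. 10 occurs with $X$ smooth.*

The codimension one theory is due to Matsushita [Ma] and Hwang–Oguiso [HO1], [HO2], and was refined by Kim [Ki]. We use the description of a Lagrangian fibration by its action variables, as in [DM] and [Fr].

Several of the models are known. Arrangement models are those of hypertoric geometry; see [DS]. Quotient cones appear in the study of isotrivial fibrations in [KLM]. Monomial cones come from Hilbert schemes of elliptic surfaces when $\ell=1$, and from the S-fold theories of [GMP] when $\ell>1$. Flat cone metrics of hypergeometric origin, which include some exceptional cones, are studied in [CHL], and the passage from rank 2 cones to spherical metrics is Panov's [Pa].

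The classification of isotrivial scale-invariant special Kähler geometries was proposed in [CDMM]. Cecotti [Ce, §2.10.4] observed that they are related to flat geometries by coverings branched along the types $II$, $III$, $IV$. Theorem 1.3 determines these coverings, up to a finite list in ranks 3 and 4.

Theorem 1.2 assumes neither isotriviality nor scale invariance. The main step of its proof is to show that $n$ action variables become single-valued on a finite cover of $B$. The obstruction is a Heisenberg subgroup of $\Gamma_b$. We exclude it by constructing a vector field which contracts $B$ to $b$.

The results have limits. We classify discriminants and monodromy groups, and not the fibers as complex spaces. We do not enumerate the exceptional cones of ranks 3 and 4, decide which models have a smooth total space, or classify the points which are not tame.

Section 2 treats action variables in codimension one. Section 3 constructs the finite cover. Theorem 1.2 is proved in Section 4, and Theorems 1.3 and 1.4 in Section 5.

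## 2. Action variables near a general singular fiber

Let $f:M\to B$ be a proper surjective map with connected fibers between manifolds of dimensions $2n$ and $n$, with $M$ Kähler. Let $\omega$ be a closed holomorphic 2-form on $M$. We use only the following properties.

- (L1) $\omega$ vanishes on every locally closed complex submanifold of a fiber.
- (L2) Over the complement of a hypersurface $D$, the map $f$ is smooth and $\omega$ is non-degenerate.
- (L3) The Hamiltonian vector fields of local holomorphic functions on $B$ extend holomorphically across $f^{-1}(D)$.

They hold in the situation of the introduction. For (L1), note that a subvariety of a Lagrangian variety is dominated by a subvariety of its resolution. From now on, $B$ is a small ball around $b$, with coordinates $u_1,\dots,u_n$.

Over $B\setminus D$ the fibers are complex tori with Lie algebra bundle $\Omega^1_B$. Let $V_{\mathbf Z}\subset V$ be their integral and real first homology. There is a surjection $\lambda:V_{\mathbf C}\otimes\mathcal O\to\Omega^1_B$, whose kernel $F$ is the Hodge subbundle. The Kähler class gives a flat symplectic form $\langle\ ,\ \rangle$ on $V$ and a Hodge norm $\|\cdot\|$ on $\Omega_B^1$.

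By [Sc], local monodromies are quasi-unipotent. A unipotent one satisfies $(T-1)^2=0$, and the symmetric form $\langle (T-1)x,y\rangle$ is semidefinite.

**Proposition 2.1** *(1) The norms $\|du_i\|$ are bounded, and $\|du_1\wedge\dots\wedge du_n\|^{-2}$ is integrable near $b$.*

*(2) There is a linear map of sheaves $V_{\mathbf C}\to\mathcal O$, $\gamma\mapsto Z_\gamma$, with $dZ_\gamma=\lambda(\gamma)$.*

*(3) Let $g:P\to B$ be holomorphic, and let $\Sigma\subset g^{-1}(B\setminus D)$ be a relatively compact subanalytic subset of $P$. If $\gamma$ is a flat section of $g^*V_{\mathbf C}$ on $\Sigma$, then $Z_\gamma\circ g$ is bounded on $\Sigma$.*

*Proof.* The flat metric on a smooth fiber is the average of the translates of the Kähler metric. So $\|du_i\|^2$ is the average of the squared length of the Hamiltonian field of $u_i$, and it is bounded by (L3). The push-forward of $(\omega\wedge\bar\omega)^n$ is a constant multiple of $\|du_1\wedge\dots\wedge du_n\|^{-2}$ times Lebesgue measure. This proves (1).

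By (L1), the integral of $\omega$ over any subanalytic 2-cycle in $f^{-1}(b)$ vanishes. After shrinking $B$, we may therefore write $\omega=d\eta$ with $\eta$ smooth. The form $\eta$ is closed on the smooth fibers, and $Z_\gamma=\pm\int_\gamma\eta$ satisfies (2).

By Hardt's triviality theorem [vD, Chapter 9], a compact ball in $B$ is a finite union of subanalytic cells, compatible with $D$, over which $f$ is subanalytically trivial. Over a cell, an integral flat section is represented by a subanalytic family of curves in a compact set. Their lengths are bounded by the Cauchy–Crofton formula, so $Z_\gamma$ is bounded on the cell. The preimages of the cells in $\Sigma$ have finitely many connected components, and (3) follows. $\Box$

Let $N\subset V$ be an isotropic subspace of dimension $k$, and put $V'=N^\perp/N$. Choose a symplectic basis $e_1,\dots,e_n,e^1,\dots,e^n$ of $V$ with $e_1,\dots,e_k\in N$, and write

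$$\lambda(e^i)=\sum_j\tau_{ij}\lambda(e_j).$$

The matrix $\tau$ is symmetric, and the Hodge metric in the frame $\lambda(e_j)$ is $(\operatorname{Im}\tau)^{-1}$. The block $(\tau_{ij})_{i,j>k}$ is the period matrix of a Hodge structure $F'$ on $V'$, the image of $F\cap N^\perp_{\mathbf C}$.

We say that $L\subset N^\perp_{\mathbf C}$ is *adapted to $N$* if it is the preimage of $\overline{F'_0}$ for some point $F'_0$ of the Siegel space of $V'$. Such an $L$ is Lagrangian. Note that $\overline{F'_0}$ is transversal to every point of that Siegel space.

**Lemma 2.2** *Let $P$ be a polydisc with first coordinate $s$, and let $g:P\to B$ be generically of rank $n$, with $g^{-1}(D)\subset\{s=0\}$. Suppose that the monodromy around $s=0$ is trivial on $N^\perp$. Let $\ell_1,\dots,\ell_n$ be a basis of a subspace adapted to $N$.*

*(1) The matrix $\tau-\frac{S}{2\pi i}\log s$ is holomorphic on $P$, for a real matrix $S$ supported in the first $k\times k$ block. Near $s=0$ we have $c\le\operatorname{Im}\tau\le C|\log|s||$ for constants $c,C>0$. In particular, $F'$ extends to $P$.*

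*(2) For $\gamma\in N^\perp_{\mathbf C}$, the function $Z_\gamma$ is holomorphic on $P$.*

*(3) The forms $du_i$, and the forms $dZ_\gamma$ for $\gamma\in N^\perp_{\mathbf C}$, are linear combinations of the $dZ_{\ell_j}$ with coefficients holomorphic on $P$.*

*Proof.* The monodromy adds to $\tau$ a real matrix $S$ supported in the first block. For a real vector $x\neq0$, the function ${}^tx\tau x$ has positive imaginary part. So a suitable exponential of it is single-valued and bounded, and ${}^tx\tau x$ is a multiple of $\log s$ plus a holomorphic function. The lower bound for $\operatorname{Im}\tau$ follows from the minimum principle. This gives (1), and (2) follows from Proposition 2.1 (3).

Write $du_i=\sum c_j\,dZ_{e_j}$. The $c_j$ are single-valued and satisfy $|c_j|^2\le\operatorname{Im}\tau_{jj}\,\|du_i\|^2$, so they are holomorphic on $P$. For $\gamma\in N^\perp_{\mathbf C}$, the coefficients of $dZ_\gamma$ in the same frame involve only the $\tau_{ij}$ with $i>k$, so they are holomorphic too. Finally, the matrix expressing the $dZ_{\ell_j}$ in this frame is invertible on $P$, because $F'$ is transversal to $\overline{F'_0}$. $\Box$

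The next proposition includes the monodromy counterpart of [HO1, Theorem 1.4].

**Proposition 2.3** *Let $p$ be a smooth point of $D$, with local monodromy $T$.*

*(1) Let $N$ be a $T$-stable isotropic subspace such that $T$ has finite order on $N^\perp$. Let $L$ be $T$-stable and adapted to $N$. If $T$ is trivial on $L$, then $Z|_L$ is a local isomorphism to $L^*$ at $p$, and we put $\kappa=1$. Otherwise, in an eigenbasis of $L$,*

$$(Z_{\ell_1},\dots,Z_{\ell_n})=(t^\kappa,x_2,\dots,x_n),\qquad 0<\kappa<1,$$

*where $(t,x_2,\dots,x_n)$ is a chart at $p$ and $D=\{t=0\}$. In both cases, for a local equation $t$ of $D$,*

$$c\,|t|^{1-\kappa}\,|\log|t||^{-n/2}\le\|du_1\wedge\dots\wedge du_n\|\le C\,|t|^{1-\kappa}.\tag{2.1}$$

*(2) Such $N$ and $L$ exist, and $\kappa$ depends only on the component of $D$. Either $T=1$, or $(T,\kappa)$ has one of the types in the table of Section 1. For the types $I$ and $I^*$, the map $T^2$ is a transvection along a rational vector $\delta$, and $Z_\delta$ vanishes on $D$.*

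*Proof.* Apply Lemma 2.2 on a cyclic cover $t=s^m$. For an eigenbasis of $L$ we get $Z_{\ell_j}=t^{\alpha_j}h_j$, with $0\le\alpha_j<1$ and $h_j$ holomorphic. Put $\beta_j=1-\alpha_j$ if $\alpha_j\ne0$, and $\beta_j=0$ otherwise. The forms $\theta_j=t^{\beta_j}dZ_{\ell_j}$ are holomorphic.

The coefficient of $dZ_{\ell_j}$ in $du_i$ is holomorphic in $s$ and has the same monodromy as $t^{\beta_j}$. Hence it is divisible by $t^{\beta_j}$, and the $\theta_j$ form a frame of $\Omega^1_B$. If $\alpha_j\ne0$, then $\theta_j\equiv\alpha_jh_j\,dt$ modulo $t$. So this happens for at most one $j$, and then $h_j$ is a unit. This gives the normal form. Lemma 2.2 (1) gives (2.1), which shows that $\kappa$ is independent of $N$ and $L$.

For (2), choose $m$ with $T^m$ unipotent, and let $N$ be the image of $T^m-1$. The limit of $F'$ at $p$ is fixed by $T$, and it defines a $T$-stable adapted subspace $L$. Since $V_{\mathbf C}/L\cong L^*$, the eigenvalues of $T$ are $e^{\pm2\pi i\kappa},1,\dots,1$. The trace is an integer, so $\kappa$ takes one of the listed values.

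Let $\delta=(T^m-1)\gamma\in N$. The function $Z_\gamma-Z_\delta\log s/2\pi i$ is single-valued with logarithmic growth, so it is holomorphic. Since $Z_\gamma$ is bounded in sectors, $Z_\delta$ vanishes on $D$. The normal form now gives $\dim N\le1$. If $N\neq0$ and $\kappa<1$, then $N_{\mathbf C}=\mathbf C\ell_1$, and $\kappa=1/2$ because $N$ is real. $\Box$

Across the components with $T=1$, the data $V,F,Z$ and the isomorphism $(V_{\mathbf C}\otimes\mathcal O)/F\cong\Omega^1_B$ extend. They then extend in codimension two by Hartogs' theorem. Hence we may work on $B^0=B\setminus\Delta$. By continuity, Lemma 2.2 remains true with $\Delta$ in place of $D$.

## 3. The finite cover attached to a tame point

In this section $\Gamma=\Gamma_b$ is virtually solvable. Fix a maximal $\Gamma$-stable isotropic subspace $N\subset V$, and put $V'=N^\perp/N$.

A normal subgroup of finite index in $\Gamma$ defines a Galois cover $\tilde B^0\to B^0$. It extends to a finite normal cover $\tilde B\to B$, with a single point over $b$. Let $Y\to\tilde B$ be the functorial log resolution of $(\tilde B,\tilde B\setminus\tilde B^0)$ [Wl], and let $E\subset Y$ be the fiber over $b$. Then $E$ is connected and projective. As $B$ is small, $\pi_1(E)=\pi_1(Y)$. So the preimage $\hat E$ of $E$ in the universal cover $\hat Y$ is connected. The group $\pi_1(B^0)$ acts on $\hat Y$ and preserves $\hat E$.

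**Lemma 3.1** *Suppose that a homomorphism $\pi_1(\tilde B^0)\to\mathbf R$ kills the meridians of all prime divisors of $\tilde B$. Then it factors through $\pi_1(Y)$. It is zero if $\tilde B$ has rational singularities.*

*Proof.* Its values $c_i$ on the meridians of the exceptional divisors $E_i$ satisfy $\sum c_i[E_i]=0$ in $H^2(Y,\mathbf R)$. They vanish by the negativity lemma. Since $\tilde B$ is contractible and Stein, the exponential sequence embeds $H^1(Y,\mathbf Z)$ in $H^1(Y,\mathcal O)$. The latter is zero when the singularities are rational. $\Box$

**Proposition 3.2** *The image of $\Gamma$ in $GL(N)$ is finite.*

*Proof.* Let $t_j$ be equations of the components of $\Delta$. The function

$$\log\|du_1\wedge\dots\wedge du_n\|-\sum(1-\kappa_j)\log|t_j|$$

is plurisubharmonic on $B^0$, because $-\log\det\operatorname{Im}\tau$ is. By (2.1), it is locally bounded above outside a subset of codimension two. So it is bounded above near $b$. Proposition 2.1 (1) shows that $\prod|t_j|^{-2(1-\kappa_j)}$ is integrable. In other words, the pair $(B,\sum(1-\kappa_j)\Delta_j)$ is Kawamata log terminal.

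Let $T$ be the monodromy of a meridian. Its unipotent part is trivial or a transvection. It preserves the isotropic subspace $N$, so it is trivial on $N$. The semisimple part of $T$ is trivial on the orthogonal complement of a symplectic plane, and $N$ meets this plane in at most a line. So $T$ acts on $N$ with order at most 2, and it acts trivially unless $\kappa=1/2$.

Suppose that the image of $\Gamma$ is infinite. Being finitely generated, linear and virtually solvable, it has a torsion-free normal subgroup of finite index with infinite abelianization. The corresponding cover $\tilde B$ is branched only over components with $\kappa=1/2$, with index 2. So $\tilde B$ is log terminal, and its singularities are rational [KM, 5.20 and 5.22]. The meridians of $\tilde B$ act trivially on $N$. This contradicts Lemma 3.1. $\Box$

We will use the following remark twice.

$(*)$ *A unipotent local monodromy $T\in\Gamma$ which is trivial on $V'$ is trivial on $N^\perp$.*

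Indeed, for $x\in N^\perp$ we have $(T-1)x\in N$, hence $\langle(T-1)x,x\rangle=0$. Semidefiniteness gives $(T-1)x=0$.

**Proposition 3.3** *The image of $\Gamma$ in $Sp(V')$ is finite.*

*Proof.* Suppose that the Zariski closure of the image has a non-trivial unipotent radical, with fixed space $K\subset V'$. Then $K\cap K^\perp$ is non-zero, isotropic and $\Gamma$-stable, which contradicts the maximality of $N$. Hence the identity component of the Zariski closure is a torus.

Choose a normal subgroup $\Gamma_1$ of finite index which maps into this torus and acts trivially on $V_{\mathbf Z}/3V_{\mathbf Z}$. Its quasi-unipotent elements are unipotent, and so they are trivial on $V'$. Form $Y$ for $\Gamma_1$. By $(*)$ and Lemma 2.2, the variation of Hodge structure $(V',F')$ extends to $Y$.

On a resolution of a component of $E$, this variation has abelian monodromy. By [De, 1.13], its complexification is a direct sum of complex variations of rank one, so its Hodge filtration is flat. Thus $F'$ is constant on $\hat E$, and its value is fixed by $\Gamma$. It follows that $\Gamma$ acts on $V'$ through a compact group.

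Together with Proposition 3.2, this shows that all eigenvalues of elements of $\Gamma$ have absolute value 1. They are roots of unity by Kronecker's theorem. So every element of $\Gamma_1$ is quasi-unipotent, hence trivial on $V'$. $\Box$

Let $U$ be the kernel of $\Gamma\to GL(N)\times Sp(V')$. It is unipotent, and $G=\Gamma/U$ is finite. From now on $\tilde B$, $Y$ and $E$ belong to $U$. By $(*)$, Lemma 2.2 applies at the smooth points of the boundary of $Y$. The functions which it extends are holomorphic at the crossings too, by Hartogs' theorem. Again $F'$ has a constant $\Gamma$-invariant value $F'_b$ on $E$.

Let $L$ be the preimage of $\overline{F'_b}$ in $N^\perp_{\mathbf C}$. Complete a basis $\delta_1,\dots,\delta_k$ of $N$ to a basis of $L$ by vectors $h_1,\dots,h_{n-k}$. Consider the column vectors

$$z=(Z_{\delta_i}),\qquad a=(Z_{h_j}),\qquad y=(Z_{\bar h_j}),$$

which are holomorphic on $\hat Y$. By Lemma 2.2 (3),

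$$du_i\in\mathcal O_{\hat Y}\cdot(da,dz),\qquad dy=\varepsilon\,da+w\,dz,\tag{3.1}$$

where $\varepsilon$ and $w$ are holomorphic matrices. The matrix $\varepsilon$ measures the difference between $F'$ and $F'_b$. It is single-valued on $Y$ and vanishes on $E$. There is a homomorphism $\mu$ from $\pi_1(Y)$ to the additive group of $(n-k)\times k$ matrices such that deck transformations act by

$$z\mapsto z,\qquad a\mapsto a+\mu z,\qquad y\mapsto y+\bar\mu z,\qquad w\mapsto w+\bar\mu-\varepsilon\mu .\tag{3.2}$$

Our aim is to prove that $\mu=0$.

**Proposition 3.4** *(1) The map $Z|_L:\hat Y\to L^*$ is constant on $\hat E$. Subtracting this constant gives a $\Gamma$-equivariant map $\varphi$. After shrinking $B$, we have $\varphi^{-1}(0)=\hat E$.*

*(2) There is a holomorphic vector field $\xi$ on $Y$ with $\xi\varphi=\varphi$.*

*Proof.* The vector $z$ has a constant value $z_0$ on $E$. By (3.2), the pluriharmonic function $a-\bar wz_0$ is single-valued on $E$, hence constant. So $a$ is both holomorphic and antiholomorphic on $\hat E$, and it is constant there. The value of $Z|_L$ on $\hat E$ is $\Gamma$-invariant, so $\varphi$ is equivariant. The zero set of $\varphi$ descends to an analytic subset of $Y$. By (3.1), the $u_i$ are locally constant on it. This proves (1).

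Over $B^0$ the map $\varphi$ is a local isomorphism. The Euler field of $L^*$ therefore defines a vector field $\xi$ on $B^0$. By Proposition 2.3 (1), it extends over the general points of $\Delta$, and it is tangent to the components with $\kappa<1$.

For a divisor of type $I$ or $I^*$, the vector $\delta$ lies in $N$ by $(*)$. The function $Z_\delta$ vanishes on the strict transform of the divisor in $Y$, which meets $E$. So $Z_\delta=\varphi(\delta)$. For type $I$, this function is a local equation of the divisor, and $\xi$ is again tangent.

Thus $\xi$ extends to $B$, and its local flow preserves $\Delta$. The flow lifts to $\tilde B$, and to $Y$ by functoriality. $\Box$

From now on $a$ and $z$ denote the components of $\varphi$. This changes neither (3.1) nor the transformation rules for $a$, $z$ and $w$.

**Proposition 3.5** *We have $\mu=0$. Consequently $U$ acts trivially on $N^\perp$, the group $G$ acts faithfully on $L$, and $\varphi$ descends to a finite $G$-equivariant map of germs $\tilde B\to L^*$.*

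*Proof.* Let $\Phi_s$ be the flow of $-\xi$ in real time, so that $\varphi\circ\Phi_s=e^{-s}\varphi$. It preserves $E$.

We first show that the flow contracts a neighborhood of $E$. Choose a smooth matrix function $m$ on $\hat Y$ which transforms by $m\mapsto m+\mu$. Its derivative $\dot m$ along the flow is single-valued, hence bounded near $E$. The function

$$\rho=|a-mz|^2+C|z|^2$$

is defined on $Y$ and vanishes exactly on $E$. The derivative of $a-mz$ along the flow is $-(a-mz)-\dot mz$. So $\dot\rho\le-\rho$ near $E$, provided that $C>\sup|\dot m|^2$.

Hence $\Phi_s$ is defined for all $s\geq0$ on a neighborhood $Y'$ of $E$ which it preserves. Locally $\rho$ is comparable to $|\varphi|^2$. The Łojasiewicz inequality therefore gives

$$\operatorname{dist}(\Phi_s(x),E)=O(e^{-\alpha s})$$

on $Y'$, for some $\alpha>0$.

Next we take the limit of $w$ along the flow. The matrix $\xi\varepsilon$ vanishes on $E$. By (3.2), $\xi w$ is then single-valued on $E$, so it equals a constant matrix $c$ there. The function $\xi w+(\xi\varepsilon)m-c$ is smooth and single-valued on $Y$, and it vanishes on $E$. Since $m\circ\Phi_s=O(1+s)$, we get

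$$\frac{d}{ds}(w\circ\Phi_s)=-c+O\big((1+s)e^{-\alpha s}\big),$$

locally uniformly on the preimage of $Y'$ in $\hat Y$. So the limit

$$w_\infty=\lim_{s\to\infty}(w\circ\Phi_s+cs)$$

exists and is holomorphic. It transforms by $w_\infty\mapsto w_\infty+\bar\mu$, and $\Phi_s^*dw_\infty=dw_\infty$.

Differentiating (3.1) gives $d\varepsilon\wedge da+dw\wedge dz=0$. Pull this back by $\Phi_s$, multiply by $e^s$, and let $s\to\infty$. Since $\varepsilon\circ\Phi_s\to0$, we obtain $dw_\infty\wedge dz=0$. By Cartan's lemma, each entry of $dw_\infty$ has the form $\sum_i g_i\,dz_i$ on $Y'\cap\tilde B^0$. The $g_i$ are single-valued, because $dw_\infty$ and $dz$ are.

The map $z$ is a submersion at the general point of every divisor of $\tilde B$. Indeed, in the normal form of Proposition 2.3, either $N_{\mathbf C}$ lies in the span of the invariant vectors, or $\ell_1\in N_{\mathbf C}$. In the second case $Z_{\ell_1}=t^{1/2}$ is a coordinate on $\tilde B$.

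So the $g_i$ are holomorphic in codimension one. By normality, they are holomorphic near the point of $\tilde B$ over $b$. In particular, $g_i\circ\Phi_s$ stays bounded as $s\to\infty$. On the other hand, $\Phi_s^*dz=e^{-s}dz$ gives $g_i\circ\Phi_s=e^sg_i$. Therefore $g_i=0$. Thus $w_\infty$ is constant near $\hat E$, and $\mu=0$.

Now $\varphi$ is single-valued on $Y$, and it descends to the normal space $\tilde B$. It is finite by Proposition 3.4 (1). The assertions about $U$ and $G$ follow from $N^\perp_{\mathbf C}=L+\bar L$. $\Box$

## 4. Structure of a tame germ

**Lemma 4.1** *Let $G\subset GL(A)$ be a crystallographic reflection group, and let $\psi:(B,b)\to(A/G,0)$ be an admissible germ. Then $B$ is the product of a linear space of weight 1 with empty discriminant and of finitely many reflection cones.*

*Proof.* Let $A^0$ be the complement of the mirrors. By homogeneity, $\psi$ corresponds to a subgroup $\Pi$ of finite index in $\pi_1(A^0/G)$. So $B$ is the germ at the vertex of a normal affine variety with a contracting $\mathbf C^*$-action. As it is smooth, this variety is a weighted affine space. In particular, $\Pi$ is generated by the meridians of the divisors lying over the mirrors.

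The image of $\Pi$ in $G$ is therefore a reflection subgroup. We replace $G$ by this subgroup and lift $\psi$ accordingly. The number $\kappa$ is the local exponent of the multivalued map from $B$ to $A$, so it does not change, and $\psi$ remains admissible.

Write $A=A^G\oplus\bigoplus A_i$ and $G=\prod G_i$, with $G_i$ irreducible on $A_i$. Then $\pi_1(A^0/G)=\prod\pi_1(A_i^0/G_i)$. Since $\psi$ is finite, each of the generators of $\Pi$ is conjugate to a power of a meridian in $A/G$. It therefore lies in one of the factors. Hence $\Pi=\prod\Pi_i$.

It follows that $B=A^G\times\prod C_i$, where $C_i$ is the normal cover of $A_i/G_i$ defined by $\Pi_i$. Each $C_i$ is smooth because $B$ is, and $\Pi_i$ maps onto $G_i$. So $C_i$ is a reflection cone. $\Box$

*Proof of Theorem 1.2.* Put $A=L^*$. The group $G$ is generated by meridians. By Proposition 2.3, these act on $A$ trivially or as reflections. The group is crystallographic, because $V_{\mathbf C}/L\cong L^*$ and $\Gamma$ preserves $V_{\mathbf Z}$.

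By Proposition 3.5, $\varphi$ induces a finite map $\psi:B\to A/G$, and $\tilde B$ is the normalization of $B\times_{A/G}A$. At the general point of any prime divisor of $B$, the map $\varphi$ has the normal form of Proposition 2.3. If the divisor lies over a mirror with stabilizer of order $m$, then $\psi$ has ramification index $\kappa m\le m$. Otherwise $\kappa=1$, and $\psi$ is unramified there. By purity of the branch locus, $\psi$ is admissible. Lemma 4.1 gives

$$B=A^G\times\prod C_i,\qquad \tilde B=A^G\times\prod\tilde C_i.$$

It remains to place the divisors of types $I$ and $I^*$. Their vectors $\delta$ define a finite $G$-stable set of rational lines in $N$. Let $N_0$ be their rational span. Then $(N_0\otimes\mathbf C)^*$ is a direct summand of $A$, made of a part of $A^G$ and some of the $A_i$. Let $W$ be the product of the corresponding $G_i$.

These $G_i$ are real, so their reflections have order 2. For them $\tilde C_i\to A_i$ is unramified, hence an isomorphism. Thus

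$$\tilde B=(N_0\otimes\mathbf C)^*\times\tilde B'$$

with $\tilde B'$ irreducible. By the proof of Proposition 3.4, a divisor of $\tilde B$ with vector $\delta$ is contained in $\{\delta=0\}\times\tilde B'$, so it equals this set. Therefore $B_0=(N_0\otimes\mathbf C)^*/W$ is an arrangement model, and we have the asserted product.

Finally we determine $\Gamma$. The group $U$ acts faithfully by translating $\tau$ by real symmetric matrices. Let $S_\delta$ be the translation given by the meridian of $\{\delta=0\}\subset\tilde B$, and put

$$\sigma=\tau-\frac1{2\pi i}\sum_\delta S_\delta\log\delta .$$

By Lemmas 3.1 and 2.2 (1), $\sigma$ is holomorphic on $\hat Y$. Its imaginary part is single-valued, hence constant on $E$. So $\sigma$ is constant on $\hat E$, and it is single-valued.

Thus a loop in $\tilde B^0$ acts only through its winding numbers around the hyperplanes $\delta=0$. It follows that $U$ is generated by the corresponding transvections. It also follows that the fundamental group of the discriminant complement in each remaining factor $C_i$ acts through $G_i$. This gives the decomposition of $\Gamma$. $\Box$

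## 5. Classification and existence of reflection cones

Let $\psi:C\to A/G$ be a reflection cone. Let $\varphi:\tilde C\to A$ be the projection, with components $a_1,\dots,a_r$. Along a divisor with $\kappa=k/e$ in lowest terms, $\tilde C\to C$ has ramification index $e$ and $\varphi$ has index $k$. So $\varphi$ ramifies only along the types $II$, $III$, $IV$, where $k=e-1$.

Let $u_1,\dots,u_r$ be homogeneous coordinates on $C$. Since $dt=\kappa^{-1}t^{1-\kappa}d(t^\kappa)$ and $\tilde C$ is normal, we have

$$du_i=\sum_j c_{ij}\,da_j,\qquad c_{ij}\in\mathcal O(\tilde C).\tag{5.1}$$

Because $G$ is crystallographic, its character field is $\mathbf Q$ or imaginary quadratic. By the classification in [ST] (see also [Po]), an irreducible group of this kind containing a reflection of order at least 3 is one of

$$G(m,p,r)\ \ (m=3,4,6),\qquad G_4,\ G_5,\ G_8,\qquad G_{25},\ G_{26},\qquad G_{32}.$$

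The last six have ranks $2,2,2,3,3,4$.

**Proposition 5.1** *Every reflection cone falls under one of the cases (1)–(3) of Theorem 1.3.*

*Proof.* If $\varphi$ is unramified, it is an isomorphism, and we are in case (1). Otherwise there is a divisor with $\kappa=(e-1)/e$ and $e\in\{3,4,6\}$. Then $G$ is in the list above.

Suppose that $G=G(m,p,r)$. Its reflections of order at least 3 are diagonal. So $\varphi$ is branched only along the coordinate hyperplanes, and it is a toric cover. There is one divisor over each hyperplane, and $G$ permutes these divisors transitively. Hence

$$\tilde C=\mathbf C^r_s/\Lambda,\qquad a_j=s_j^{\,e-1},$$

where $\Lambda$ is a diagonal group without reflections.

The action of $G$ lifts to $\mathbf C^r_s$, and the lifts form a monomial group $\hat G$ with $C=\mathbf C^r_s/\hat G$. Since $C$ is smooth, $\hat G$ is a reflection group. It is transitive on the axes, and the pointwise stabilizer of $s_1=0$ has order $e$. After rescaling the coordinates, $\hat G=G(e\ell,\ell,r)$ for some $\ell$. Putting $t_j=s_j^e$, we get $C=\mathbf C^r_t/G(\ell,\ell,r)$ and $a_j=t_j^\kappa$.

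For $r=1$ we may take $\ell=1$. For $r\geq2$ we have $m=e\ell/\gcd(\ell,e-1)$. The condition $m\in\{3,4,6\}$ gives exactly the seven pairs in case (2). Conversely, these formulas define reflection cones.

Suppose that $G$ is one of the other six groups. By (5.1), each $u_i$ has weight at least 1. The product of the degrees of $G$ is $|G|$, so

$$\deg\psi=\frac{|G|}{\prod_i\operatorname{wt}(u_i)}\le|G|.$$

The finitely generated group $\pi_1(A^0/G)$ has only finitely many subgroups of bounded index. So there are finitely many such cones. $\Box$

**Proposition 5.2** *The exceptional cones of rank 2 are the fourteen listed in Theorem 1.3.*

*Proof.* Using $G_4\subset G_5$, we regard $\psi$ as an admissible map to $A/G_5$ or $A/G_8$. The image $\bar G$ in $PGL(A)$ is tetrahedral for $G_5$ and octahedral for $G_8$. The map $\mathbf P(A)\to\mathbf P(A)/\bar G$ has three branch values, of orders $(2,3,3)$ and $(2,3,4)$ respectively. The mirrors correspond to the two values of order 3 for $G_5$, and to the value of order 4 for $G_8$.

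Dividing by $\mathbf C^*$ gives a map

$$\beta:\mathbf P_1=(C\setminus0)/\mathbf C^*\longrightarrow\mathbf P(A)/\bar G$$

of some degree $d$. The source has coordinates $[u^p:v^q]$ with $p,q$ coprime, and $u^p$ has weight $|\bar G|/d$. For $x\in\mathbf P_1$, let $n_x$ be $p$ on the axis $u=0$, $q$ on the axis $v=0$, and 1 elsewhere. Let $\kappa_x$ be the exponent of the corresponding curve in $C$.

The multivalued lift of $\beta$ to $\mathbf P(A)$ has monodromy $\bar G$. Its local exponent at $x$ is

$$\theta_x=\kappa_x/n_x=j_x/m_x,\tag{5.2}$$

where $j_x$ is the local degree of $\beta$ and $m_x$ is the order of $\beta(x)$. Admissibility says that $\kappa_x\le1$ over the mirrors and $\kappa_x=1$ elsewhere.

Conversely, suppose that $\beta$ and numbers $n_x$ satisfy these conditions, where at most two $n_x$ exceed 1 and these are coprime. Choose coordinates $[u^p:v^q]$ accordingly. The three special fibers of $\beta$ are given by forms in $u^p,v^q$ with sum zero. By (5.2), the form over the value of order 2 is a square in $\mathbf C[u,v]$. For $G_8$, the form over the value of order 3 is also a cube. Now the discriminant of $G_5$ is $g(g-h^2)=0$, and that of $G_8$ is $g^3=h^2$, in suitable basic invariants $g,h$. So extracting these roots gives an admissible map $\psi$, unique up to scaling.

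It remains to list the data $(\beta,n_x)$. Call $x$ *special* if $\theta_x\ne1$. There are at least three special points, because $\bar G$ is not cyclic. When there are exactly three, the lift of $\beta$ is a Schwarz triangle map, determined by its exponents. We use the following facts from [Sw].

- Replacing two exponents $\theta$ by $1-\theta$ preserves irreducibility of the monodromy. In the irreducible case it preserves the projective monodromy group.
- The triples $(\frac12,\frac13,\frac13)$ and $(\frac23,\frac13,\frac13)$ are tetrahedral.
- The triples $(\frac12,\frac13,\frac14)$ and $(\frac23,\frac14,\frac14)$ are octahedral.
- The triple $(\frac13,\frac13,\frac13)$ is reducible, and $(\frac13,\frac14,\frac14)$ has infinite monodromy.

*The tetrahedral case.* Let $e$ count the special points over the value of order 2. They have $n_x=2$, so $e\le1$. Let $x_j$ count the points of local degree $j$ over the two values of order 3. The Riemann–Hurwitz formula gives

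$$d=12-3e-4x_1-2x_2.$$

The inequality $x_1+2x_2\le2d$ becomes $2e+3x_1+2x_2\le8$. With three special points, we get the following possibilities.

| exponents | $d$ | $n_x$ at the points with $\theta_x=\frac13$ | cones |
|---|---|---|---|
| $\frac12,\frac13,\frac13$ | 1 | $(1,1),(1,3)$ | quotient cones |
| $\frac12,\frac13,\frac23$ | 3 | $3,\ 1$ | 1, 2 |
| $\frac12,\frac23,\frac23$ | 5 | | 4 |
| $\frac13,\frac13,\frac23$ | 2 | $(1,1),(1,2),(1,3),(2,3)$ | 6–9 |
| $\frac13,\frac23,\frac23$ | 4 | | none: reducible |
| $\frac23,\frac23,\frac23$ | 6 | | 3 |

With more special points, we have $x_1=0$ and $(e,x_2)=(1,3)$ or $(0,4)$. The first would need three double points in two fibers of degree 3, which is impossible. In the second, $\beta$ is the quotient by a Klein four-group. Its lift has full monodromy, because the four-group and $\bar G$ have no common non-trivial quotient. This is cone no. 5.

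The group of the cone is $G_4$ exactly when all points with $\kappa_x<1$ lie over one value of order 3. Among the exceptional cones, this happens for $d=3$ and $d=6$.

*The octahedral case.* Let $e_2,e_3\le1$ count the special points over the values of orders 2 and 3. Let $x_j$ count the points of local degree $j$ over the value of order 4. Then

$$d=24-6e_2-8e_3-9x_1-6x_2-3x_3.$$

The inequality $x_1+2x_2+3x_3\le d$ becomes

$$3e_2+4e_3+5x_1+4x_2+3x_3\le12.$$

The local monodromies generate the quotient $S_3$ of $\bar G$, and their product is 1. Exactly $o=e_2+x_1+x_3$ of them are odd, and exactly $e_3$ have order 3 in $S_3$. So either $o=4$, or $o=2$ and $e_3=1$.

If $o=4$, then $(e_2,x_3,d)$ is $(0,4,12)$ or $(1,3,9)$. All local degrees over the value of order 4 equal 3. So $\beta$ comes from a subgroup of index $d$ in the $(2,3,3)$ triangle group, which has order 12. Hence $d=12$, and $\beta$ is the modular covering of level 3. Its lift has full monodromy, since the congruence subgroup of level 3 maps onto $PSL_2(\mathbf Z/4)=\bar G$. This is cone no. 14.

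If $o=2$ and $e_3=1$, there are three special points.

| exponents | $d$ | $n_x$ at the point with $\theta_x=\frac14$ | cones |
|---|---|---|---|
| $\frac13,\frac12,\frac14$ | 1 | $1$ | quotient cone |
| $\frac13,\frac12,\frac34$ | 7 | | 10 |
| $\frac13,\frac14,\frac34$ | 4 | $1,\ 2,\ 4$ | 11–13 |
| $\frac13,\frac34,\frac34$ | 10 | | none: infinite monodromy |

In every case, the weights and types follow from $\operatorname{wt}(u^p)=|\bar G|/d$ and (5.2). $\Box$

**Proposition 5.3** *There are exceptional cones with weights $(\frac65,\frac95,\frac{12}5)$ and $(2,3,4,5)$.*

*Proof.* Let $G=G_{25}$ for $r=3$, and $G=G_{32}$ for $r=4$. All mirrors of $G$ have stabilizers of order 3. By [OS], the space $A/G$ with its discriminant is isomorphic to the space of unordered $(r+1)$-tuples of complex numbers with sum zero. These numbers have weight 3 for $r=3$, and weight 6 for $r=4$.

Let $C$ be the space of polynomials $y^{r+2}+u_1y^r+\dots+u_ry$. Let $\psi$ send a polynomial to its critical values, translated to have sum zero. This is the Lyashko–Looijenga map [Lo]. It is finite. It ramifies with index 3 where two critical points coincide, with index 2 where two distinct critical points have the same value, and along no other divisor.

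So $\psi$ is admissible, and the discriminant of $C$ is a single irreducible divisor of type $IV$. The variable $y$ has weight $3/5$ for $r=3$ and weight 1 for $r=4$, which gives the stated weights.

No $u_i$ has weight 1, and the discriminant is irreducible. So the product in Lemma 4.1 consists of one reflection cone. Quotient cones, and monomial cones of rank at least 2, have a divisor with $\kappa\le1/2$. Hence $C$ is exceptional. $\Box$

Propositions 5.1–5.3 prove Theorem 1.3.

*Proof of Theorem 1.4.* A reflection representation is defined over its character field. So $G$ preserves a lattice $\Lambda\subset A^*$ which is a module over an imaginary quadratic order. Then $T=A^*/\Lambda$ is an abelian variety. Let $x_j$ be its linear coordinates, dual to the $a_j$. Let $M$ be the functorial resolution of $(\tilde C\times T)/G$, with its projection $f:M\to C$.

The form $\omega=\sum da_j\wedge dx_j$ is $G$-invariant. On a smooth generically finite cover of $M$, it is pulled back from $A\times T$. It is therefore holomorphic on $M$ and satisfies (L1). Property (L2) is clear. By (5.1), the Hamiltonian field of $u_i$ is $\pm\sum c_{ij}\,\partial/\partial x_j$. It is regular on $\tilde C\times T$ and lifts to $M$, which gives (L3). The action variables are the linear combinations of the $a_j$, so the model of $f$ at the origin is $C$.

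The origin of $T$ gives a section of $f$ outside a subset of codimension two in $C$. Along this section, the Hamiltonian fields span an isotropic space which pairs perfectly with the tangent space of the section. So $\omega$ is non-degenerate there. The effective vertical divisor $K=\operatorname{div}(\omega^r)$ thus misses the section. It follows that $f_*\mathcal O(mK)=\mathcal O_C$ for all $m\ge0$.

We use the following case of [HX, Theorem 1.1]: a projective morphism from a smooth variety which has a good minimal model over a dense open subset of the base has one over the whole base. Let $X\to C$ be such a model of $M$. The push-forward of $K$ is semiample over $C$, and every section of a multiple of it is a function on $C$ times the tautological section. So this divisor is zero. Hence $X$ is a terminal symplectic variety, as required.

For the smooth example we use the relative Prym construction of [MT]. Consider the plane quartics

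$$x^4=y^3+uy+u'x+v,\qquad (u,u',v)\in\mathbf C^3 .$$

Each has a single point at infinity and is smooth there, so all of them are integral. After blowing up their twelve infinitely near base points, the curves are disjoint from the divisor of $dx\wedge dy$. Their relative compactified Jacobian is then a smooth symplectic variety with a Lagrangian fibration over $\mathbf C^3$ ([Mu], [DM, Chapter 8]).

The involution induced by $x\mapsto-x$ and the involution given by dualizing sheaves are both antisymplectic. The fixed locus of their composite is smooth and symplectic. Its component containing the zero section over $u'=0$ is a fourfold, with a projective Lagrangian fibration over the $(u,v)$-plane by Prym surfaces.

The holomorphic 1-forms on these surfaces are spanned by $dy/x^3$ and $y\,dy/x^3$. The automorphism $x\mapsto ix$ multiplies both by the same scalar. So the family is isotrivial, and its monodromy is finite. The discriminant is the cuspidal curve $4u^3+27v^2=0$. Near a general point of it, the quartics degenerate like $x^4=y^2-t$. The action variable $\oint x\,dy$ has order $t^{3/4}$, so the type is $III$. By Theorems 1.2 and 1.3, the germ at the origin is cone no. 10. $\Box$
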